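\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\Exc}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\renewcommand{\Im}{\operatorname{Im}}
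\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}

\title{Extended states for inhomogeneous random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency matrix of the generalized random graph at bounded mean degree, and that of its local limit, assuming only that the weights have a finite mean. We give an explicit criterion for the limit to have absolutely continuous spectrum near a given energy. It has absolute constants and applies to every weight distribution. For power-law degrees with exponent between $2$ and $5/2$ and a large constant mean degree, we show that there is no mobility edge: the spectrum is absolutely continuous on the whole real line, apart from eigenvalues of finite trees. For arbitrarily small mean degree, the same holds outside a bounded interval. In these regions almost all eigenvectors of the finite graph are delocalized, except those belonging to eigenvalues of small trees. The main tool is an inequality satisfied by every real boundary value of the resolvent. We prove it by constructing resonant paths from the Fourier decay of Furstenberg measures.
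\end{abstract}

\section{Introduction}

\subsection{Overview}

The adjacency matrix $A$ of a sparse random graph is the Hamiltonian of a particle hopping in a disordered medium. Following Anderson \cite{And58}, one wants to know at which energies its eigenvectors are localized, and at which they are spread over many vertices. At bounded mean degree the graph has a random tree as its local limit. The spectral form of the question is then to find the energies at which this tree has absolutely continuous spectrum, or \emph{extended states}.

We consider the generalized random graph, in which each vertex has a weight that prescribes its expected degree. Under a second moment assumption on the weights, Buc--d'Alch\'e and Knowles \cite{BK26} proved that eigenvectors with eigenvalue $|\lambda|\gg\sqrt{\log N/\log\log N}$ are semilocalized around vertices of degree about $\lambda^2$. For power-law weights they also proved that the extremal eigenvectors are localized around a single vertex. For the Erd\H{o}s--R\'enyi graph of logarithmic degree, see \cite{ADK21,ADK24}. These results support a familiar picture, in which vertices of large degree trap the particle and a mobility edge separates localized tails from an extended bulk. They leave open whether a strongly inhomogeneous graph of bounded mean degree has extended states, where these lie, and whether the picture survives when the variance is infinite.

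Extended states were constructed for the Anderson model on regular trees by Klein \cite{Kle98} and by Aizenman and Warzel \cite{AW13}. For Galton--Watson trees they were constructed by Keller \cite{Kel12}, Bordenave \cite{Bor15}, and Arras and Bordenave \cite{AB23}. These three works need the number of children to be concentrated around its mean. For scale-free graphs of infinite variance, this mean is infinite. Supercriticality alone is not enough either: Becker and Oltman \cite{BO26} showed that slightly supercritical percolation on a regular tree has no absolutely continuous spectrum.

This paper has three main results. Theorem \ref{thm:criterion} is a criterion for extended states that holds for every weight distribution. It implies, for instance, that they exist as soon as, for some $t$, more than a fraction $450/\sqrt t$ of the half-edges belong to vertices of weight at least $t$. Theorem \ref{thm:bulk} shows that if the weights are of a large order $d$, with an arbitrary tail, then all energies up to order $d$ are extended. This is far beyond the bulk, whose width is of order $\sqrt d$. Theorem \ref{thm:scalefree} shows that the familiar picture fails for power-law degrees with exponent below $5/2$. All large energies are extended, however small the mean degree, and for large mean degree there is no mobility edge at all.

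The role of the tail can be guessed as follows. A star of degree $\lambda^2$ has eigenvalue $\lambda$, and two stars with adjacent centres are coupled by a matrix element of order one. Suppose that the weights have tail $t^{-\alpha}$, so that the degree exponent is $\alpha+1$. A vertex of degree $\lambda^2$ then has about $\lambda^{4-2\alpha}$ neighbours of comparable degree, and their energies fill an interval of length $\lambda$. Hence about $\lambda^{3-2\alpha}$ of them are resonant with it. The exponent $5/2$ is already known to govern the largest eigenvalue \cite{CLV03} and the principal eigenvector \cite{PC16}. Our results concern fixed energies, and thus a positive fraction of all eigenvectors.

The proof has three parts. The first is the \emph{resonance bound}, Proposition \ref{prop:resonance}: if the resolvent is real at some energy, then a vertex has on average at most one resonant neighbour. This is in the spirit of \cite{And58,ATA73}, and the mechanism behind it is the resonant delocalization of \cite{AW13}. That work needs a potential with a density, whereas our disorder is discrete. We produce a density from Li's theorem on Furstenberg measures \cite{Li22}, and we replace the second moment argument of \cite{AW13} with a first moment count of paths whose transfer matrix is bounded. The second part is a continuity argument in the spectral parameter, as in the proofs of local laws \cite{EKYY13}. It shows that at high energy the vertices of large weight obey the mean-field equation of \cite{DGMS03,NN13}. For L\'evy matrices, delocalization through a self-consistent equation was obtained in \cite{BG13}. The third part removes the singular spectrum. It combines spectral averaging \cite{SW86} and Poltoratski's theorem, which were used together in \cite{JL06}, with a zero-one law.

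\paragraph{Conventions and notations.}
The letters $c,C$ stand for positive constants whose value may vary, and $X\asymp Y$ means $cY\le X\le CY$. We write $\HH$ for the open upper half-plane, $\overline\HH$ for its closure in the Riemann sphere, and $\overline\R=\R\cup\{\infty\}$ for its boundary. The Lebesgue measure of $S\subset\R$ is $|S|$. The basis vector at a vertex $x$ is $\one_x$. We write $\E[X;\Omega]$ for the expectation of $X$ restricted to the event $\Omega$.

\subsection{Model and assumptions}

Given positive weights $w_1,\dots,w_N$, the generalized random graph contains each edge $\{x,y\}$ independently with probability
\[
p_{xy}=\frac{w_xw_y}{\sum_u w_u+w_xw_y}\,.
\]
We denote its adjacency matrix by $A$. The following assumption is in force throughout.

\begin{assumption}\label{hyp:weights}
There is a random variable $W>0$ with finite mean such that the empirical distribution of the weights converges weakly to the law of $W$, and $\frac1N\sum_xw_x\to\E W$.
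\end{assumption}

Let $W^*$ be the size-biased weight, $\P(W^*\in\dd w)=w\,\P(W\in\dd w)/\E W$. The graph converges locally in probability to the following tree $\Tree$; see \cite[Chapter 3]{vdH24}. The root $o$ has a weight distributed as $W$, the other vertices have independent weights distributed as $W^*$, and a vertex of weight $w$ has a Poisson number of children with mean $w$. Since $\Tree$ is unimodular, its adjacency operator is almost surely essentially self-adjoint on the finitely supported vectors \cite[Proposition 2.2]{Bor17}. We call its closure $A_\Tree$. We write $\mu_{xy}$ for the spectral measure of the pair $\one_x,\one_y$, and $\bar\mu=\E\mu_{oo}$ for the density of states.

Some of our results concern power laws, in the following sense.

\begin{assumption}\label{hyp:power}
We have $W=dW_0$, where $d>0$ and $W_0\ge1$ has a density $\asymp w^{-\alpha-1}$ on $[1,\infty)$.
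\end{assumption}

Let $\Exc$ be the countable set of all eigenvalues of finite trees. Two copies of a finite tree attached to the same vertex carry a finitely supported eigenvector, so eigenvalues in $\Exc$ cannot be avoided. See \cite{Sal20} for a study of these atoms.

\begin{definition}\label{def:extended}
An open set $U\subset\R$ is \emph{extended} if $\Tree$ is infinite with positive probability, and almost surely on this event the following hold.
\begin{enumerate}[label=(\roman*)]
\item The absolutely continuous part of $\mu_{oo}$ has a positive density almost everywhere in $U$.
\item The operator $A_\Tree$ has no singular continuous spectrum in $U$, and all of its eigenvalues in $U$ belong to $\Exc$.
\end{enumerate}
\end{definition}

\subsection{Extended states}

For any weight distribution there is a deterministic set $\Sigma\subset\R$ which, almost surely on the event that $\Tree$ is infinite, is an essential support of the absolutely continuous part of $\mu_{oo}$; see Lemma \ref{lem:dichotomy} below. Our criterion is stated in terms of the function
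\[
\Psi(z)=\E\,\frac{W^*}{|z-W^*/z|}\,,\qquad z\in\HH\,.
\]
The denominator is the modulus of the inverse Green function at the centre of a star of degree $W^*$.

\begin{theorem}[Criterion for extended states]\label{thm:criterion}
For every weight distribution, every $\lambda\in\R$ and every $\eta>0$,
\[
\bigl|[\lambda-\eta,\lambda+\eta]\setminus\Sigma\bigr|\le300\biggl(1+\frac{\eta}{\Psi(\lambda+\ii\eta)}\biggr)\,.
\]
\end{theorem}

Thus most energies of a long interval lie in $\Sigma$ whenever $\Psi$ is large. In the next two results there is no exceptional set of positive measure, and the singular spectrum is identified.

\begin{theorem}[Large weights]\label{thm:bulk}
Let $W=dW_0$, where $W_0\ge1$ is any random variable with finite mean. There are $c,d_0>0$, depending only on the law of $W_0$, such that $(-cd,cd)$ is extended for all $d\ge d_0$.
\end{theorem}

\begin{theorem}[Absence of a mobility edge]\label{thm:scalefree}
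Suppose that Assumption \ref{hyp:power} holds with $1<\alpha<3/2$.
\begin{enumerate}[label=(\roman*)]
\item There is $d_0$, depending only on the law of $W_0$, such that the whole real line is extended for all $d\ge d_0$.
\item For every $d>0$ there is $E_0$ such that $\{E:|E|>E_0\}$ is extended.
\end{enumerate}
\end{theorem}

These theorems have the following consequence for the finite graph.

\begin{corollary}[Delocalization]\label{cor:finite}
Let $J$ be a closed interval of positive length, possibly unbounded, contained in an extended set. Then $\bar\mu(J\setminus\Exc)>0$. For every $\epsilon\in(0,1/4)$ there is a finite set $\Exc_\epsilon\subset\Exc$ such that the following holds with probability tending to one. For any orthonormal basis $(\mathbf q_i)$ of eigenvectors of $A$, with eigenvalues $(\lambda_i)$,
\begin{align*}
\#\{i:\lambda_i\in J\setminus\Exc_\epsilon\}&\ge(\bar\mu(J\setminus\Exc)-\epsilon)N\,,\\
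\#\{i:\lambda_i\in J\setminus\Exc_\epsilon,\ \|\mathbf q_i\|_\infty\ge\epsilon\}&\le\epsilon N\,.
\end{align*}
\end{corollary}

We give three applications of Theorem \ref{thm:criterion}.

\begin{example}[A tail condition]\label{ex:tail}
We have $\Psi(\ii R)=\E\frac{RW^*}{R^2+W^*}\ge\frac R2\,\P(W^*\ge R^2)$. Hence
\begin{equation}\label{eq:tail}
\bigl|[-R,R]\setminus\Sigma\bigr|\le\frac{900}{\P(W^*\ge R^2)}\,.
\end{equation}
In particular $|\Sigma|>0$ as soon as $\sqrt t\,\P(W^*\ge t)>450$ for a single value of $t$.
\end{example}

\begin{example}[Regularly varying weights]
Let $\P(W\ge t)=L(t)t^{-\alpha}$ with $L$ slowly varying and $1<\alpha<3/2$. Then \eqref{eq:tail} gives $|[-R,R]\setminus\Sigma|\le R^{2\alpha-2+o(1)}=o(R)$.

The conclusion $|[-R,R]\setminus\Sigma|=o(R)$ persists in the borderline case $\P(W\ge t)\sim ct^{-3/2}$. Indeed, $\lambda$ times the law of $W^*/\lambda^2$ then converges vaguely on $(0,\infty)$ to a multiple of $u^{-3/2}\dd u$. Therefore $\liminf_{\lambda\to\infty}\Psi(\lambda+\ii\epsilon\lambda)\ge c\log(1/\epsilon)$ for every small $\epsilon>0$.

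Bond percolation with parameter $p$ replaces $W$ with $pW$. In all of these cases extended states thus survive for every $p>0$. In other words, the quantum percolation threshold vanishes.
\end{example}

\begin{example}[The second moment]
If $\E W^2<\infty$, then $\Psi(\lambda+\ii\eta)\to0$ as $|\lambda|\to\infty$, uniformly in $\eta\ge1$. The criterion then says nothing at high energy, in line with \cite{BK26}. No weaker moment condition can exclude extended states at arbitrarily high energies. To see this, let $0\le\phi(t)=o(t^2)$. Give $W$ an atom of mass $j^2/t_j^2$ at $t_j\ge j^2$ for each $j\ge1$, and put the remaining mass at $1$. If $t_j$ grows fast enough, then $\E[W+\phi(W)]<\infty$. On the other hand $\Psi(\sqrt{t_j}+\ii j)\ge j/(3\E W)$. So $\Sigma$ fills the interval of radius $j$ around $\sqrt{t_j}$ up to a set of bounded measure.
\end{example}

\begin{remark}
We prove nothing on the localized side. The heuristics above suggest that the range of $\alpha$ in Theorem \ref{thm:scalefree} is optimal up to its endpoint, but we do not show this. Corollary \ref{cor:finite} is qualitative: it gives no rate for $\|\mathbf q_i\|_\infty$.
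\end{remark}

\subsection{The resolvent and its boundary values}

We collect the basic facts used in all of the proofs. Let $T_x$ be the subtree formed by $x$ and its descendants. Deleting finitely many edges is a bounded perturbation, so the adjacency operators of all subtrees that occur below are essentially self-adjoint. For $z\in\HH$, let $G_{xy}(z)$ be the entries of $(A_\Tree-z)^{-1}$, and let $\Gamma_x(z)$ be the diagonal entry at $x$ of the resolvent of $T_x$. Then $\Gamma_o=G_{oo}$, and Schur's formula gives
\begin{equation}\label{eq:recursion}
\Gamma_x=-\frac1{z+s_x}\,,\qquad s_x=\sum_{y\text{ child of }x}\Gamma_y\,,\qquad \Im\Gamma_x=|\Gamma_x|^2\Im(z+s_x)\,.
\end{equation}

For $x\ne o$, the tree $T_x$ is a copy of a tree $T$ whose root has weight $W^*$. We write $\xi$, $s$, $\Gamma$ for the number of children and the quantities \eqref{eq:recursion} at the root of $T$, and $\nu_z$ for the law of $\Gamma(z)$. We set $p_k=\P(\xi=k)>0$ and $f(r)=\E r^\xi$. Given $W^*=w$, the values $\Gamma_y$ at the children of the root form a Poisson process of intensity $w\nu_z$. Mecke's formula therefore reads
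\begin{equation}\label{eq:mecke}
\E\sum_{y}h(W^*,\Gamma_y,s-\Gamma_y)=\E\bigl[W^*h(W^*,\Gamma',s)\bigr]\,,\qquad h\ge0\,,
\end{equation}
where $\Gamma'$ has law $\nu_z$ and is independent of $(W^*,s)$. Since trees are bipartite, $\Gamma(-\bar z)=-\overline{\Gamma(z)}$.

By Fatou's theorem and Fubini's theorem, for almost every $E$ all of the boundary values $\Gamma_x(E+\ii0)$ exist and are finite almost surely. Let $\Sigma$ be the set of such $E$ for which $\P(\Im\Gamma(E+\ii0)>0)>0$.

\begin{lemma}\label{lem:dichotomy}
Almost surely on the event that $\Tree$ is infinite, the density of the absolutely continuous part of $\mu_{oo}$ is positive almost everywhere on $\Sigma$ and vanishes almost everywhere outside $\Sigma$.
\end{lemma}
\begin{proof}
The density is $\frac1\pi\Im\Gamma_o(E+\ii0)$. When all boundary values are finite, they are nonzero by \eqref{eq:recursion}, and $\Gamma_x$ is real if and only if $\Gamma_y$ is real for all children $y$. So the probability $r$ that $\Gamma(E+\ii0)$ is real solves $r=f(r)$. For $E\in\Sigma$ we have $r<1$, and hence $r$ is the extinction probability. Finite trees have real boundary values, so almost surely $\Gamma_y$ is real exactly when $T_y$ is finite. Fubini's theorem concludes the proof.
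\end{proof}

To treat every energy, and not just almost every energy, we use the compactness of $\overline\HH$.

\begin{definition}
A \emph{limit point} at $E\in\R$ is a limit in law of $(W^*,s(z_j))$ in $(0,\infty)\times\overline\HH$, along a sequence $z_j\in\HH$ with $z_j\to E$. We denote it again by $(W^*,s)$, and we write $\nu$ for the law of $\Gamma=-1/(E+s)$, which is the weak limit of $\nu_{z_j}$. The limit point is \emph{real} if $s\in\overline\R$ almost surely.
\end{definition}

\section{The resonance bound}\label{sec:resonance}

The aim of this section is the following inequality, in which $1/\infty=0$.

\begin{proposition}\label{prop:resonance}
Let $E\ne0$. Every real limit point at $E$ satisfies
\[
\E\,\frac{W^*}{1+|E+s|}\le1\,.
\]
\end{proposition}

Throughout the section we suppose that a real limit point, reached along $z_j\to E\neq0$, violates this bound. We write $\nu_j=\nu_{z_j}$. Choose $K$, not an atom of $W^*$, such that
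\begin{equation}\label{eq:b}
b:=\E\biggl[\frac{W^*}{1+|E+s|};\,W^*\le K,\ |E+s|\le K\biggr]>1\,.
\end{equation}
Define the finite measure
\begin{equation}\label{eq:Pi}
\Pi_j=\E\bigl[W^*;\,W^*\le K,\ z_j+s(z_j)\in\cdot\,\bigr]=\sum_{k\ge0}c_k\,\delta_{z_j}*\nu_j^{*k}\,,
\end{equation}
where $c_k=\E[\ee^{-W^*}(W^*)^{k+1}/k!;\,W^*\le K]$. Note that
\[
0<c_k\le(k+1)p_{k+1}\,,\qquad \sum_kkc_k\le K^2\,.
\]
The measures $\Pi_j$ converge weakly to a measure on $\overline\R$. We denote its restriction to $\R$ by $\Pi$.

Along a path of the tree, \eqref{eq:recursion} is a composition of the maps
\[
g_a(\gamma)=-\frac1{a+\gamma}\,,\qquad\text{with matrices}\qquad M_a=\begin{pmatrix}0&-1\\1&a\end{pmatrix}.
\]
The \emph{potential} $a$ is $z$ plus the sum of $\Gamma_y$ over the children off the path. By \eqref{eq:mecke}, summing over the paths through vertices of weight at most $K$ amounts to integrating each potential against $\Pi_j$.

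We shall use two explicit atoms of $\nu_j$, given by a leaf and by a star with $\ell$ leaves, for a fixed integer $\ell>E^2$:
\begin{equation}\label{eq:atoms}
\gamma_1=-\frac1{z_j}\,,\qquad\gamma_2=-\frac1{z_j-\ell/z_j}\,.
\end{equation}
Their masses are bounded below uniformly in $j$, and they converge to nonzero real numbers of opposite signs.

\subsection{Smoothing the potential}

\begin{lemma}\label{lem:density}
For every $R>0$ there is $c>0$ such that $\Pi(\dd a)\ge c\,\dd a$ on $[-R,R]$.
\end{lemma}

The proof relies on the following special case of \cite[Theorem 1.5]{Li22}.

\begin{theorem}[Li]\label{thm:Li}
Let $\mathsf m$ be a compactly supported probability measure on $\SL$ whose support generates a Zariski dense subgroup. Let $\varrho$ be the $\mathsf m$-stationary probability measure on $\overline\R$. There is $\epsilon>0$ such that for every smooth compactly supported $r:\R\to[0,1]$ we have $\int\ee^{\ii\omega x}r(x)\varrho(\dd x)=O(|\omega|^{-\epsilon})$ as $|\omega|\to\infty$.
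\end{theorem}

\begin{proof}[Proof of Lemma \ref{lem:density}]
We first find a part of $\nu$ to which Theorem \ref{thm:Li} applies. By \eqref{eq:b} we have $\Pi(\R)>1$. Choose a continuous compactly supported $\chi:\mathbb C\to[0,1]$, equal to one near $E$ and near $E-1/E$, with $\int\chi\,\dd\Pi>1$. Then choose $t\in(0,p_0)$ with $\int\chi\,\dd\Pi-K^2t>1$.

Let $\mathcal M_j$ be the set of measures $\varrho$ of total mass $t$ with $0\le\varrho\le\nu_j$. It is convex and weakly compact. For $\varrho\in\mathcal M_j$ set
\[
\Pi^\varrho=\chi\cdot\sum_{k\ge0}c_k\,\delta_{z_j}*(\nu_j-\varrho)^{*k}\le\Pi_j\,.
\]
Its total mass $|\Pi^\varrho|$ is at least $\int\chi\,\dd\Pi_j-K^2t$, which exceeds one for large $j$. The law of $s(z_j)$ is $\sum_kp_k\nu_j^{*k}$, and
\[
p_{k+1}\nu_j^{*(k+1)}\ge(k+1)p_{k+1}\,\varrho*(\nu_j-\varrho)^{*k}\ge c_k\,\varrho*(\nu_j-\varrho)^{*k}\,.
\]
Hence \eqref{eq:recursion} gives $\int(g_a)_*\varrho\;\Pi^\varrho(\dd a)\le\nu_j$. It follows that
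\[
\varrho\longmapsto\frac1{|\Pi^\varrho|}\int(g_a)_*\varrho\;\Pi^\varrho(\dd a)
\]
is a weakly continuous map from $\mathcal M_j$ to itself. By the Schauder--Tychonoff theorem it has a fixed point $\varrho_j$.

Along a subsequence, $\varrho_j\to\varrho\le\nu$ and $\Pi^{\varrho_j}\to\Pi'\le\Pi$, where $\Pi'$ has compact support in $\R$. The map $(a,\gamma)\mapsto g_a(\gamma)$ is continuous on the sphere for finite $a$. So $\varrho/t$ is stationary for the image of $\Pi'/|\Pi'|$ under $a\mapsto M_a$. The terms $k=0,1$ show that
\[
\Pi^{\varrho_j}\ge c_0\,\delta_{z_j}+c_1(p_0-t)\,\delta_{z_j-1/z_j}\,,
\]
so $\Pi'$ charges two distinct points $a,a'$. The matrices $M_a^{-1}M_{a'}$ and $M_{a'}M_a^{-1}$ are nontrivial unipotent matrices, one upper and one lower triangular. They generate a Zariski dense subgroup.

Since $g_a(\infty)=0$, the measure $\varrho$ is not concentrated at $\infty$, and we may choose $r$ in Theorem \ref{thm:Li} with $\int r\,\dd\varrho>0$. For $k>1/\epsilon$ the measure $(r\varrho)^{*k}$ has an integrable Fourier transform, and hence a continuous density. Thus $(\nu|_\R)^{*k}$ dominates a multiple of Lebesgue measure on some interval. Higher convolution powers do so on arbitrarily long intervals. By convolving with the limits of the atoms \eqref{eq:atoms}, we may translate such an interval in either direction until it covers $[-R-E,R-E]$. Finally, \eqref{eq:Pi} gives $\Pi\ge c_k\,\delta_E*(\nu|_\R)^{*k}$ for every $k$.
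\end{proof}

\subsection{Transparent paths}

Let $\Lambda_n$ be the image of $\Pi^{\otimes n}$ under $(a_1,\dots,a_n)\mapsto M_{a_1}\cdots M_{a_n}$. We show that it gives a large mass to bounded matrices. The idea is to join two long paths by a short one, tuned so that the second path expands what the first one contracts. Compare the local limit theorem for random walks on semisimple groups \cite{Bou81}.

\begin{lemma}\label{lem:haar}
On every compact subset of $\SL$, the measure $\Lambda_4$ dominates a positive multiple of Haar measure.
\end{lemma}
\begin{proof}
The matrix $g=M_{a_1}M_{a_2}M_{a_3}$ has entries $g_{11}=-a_2$, $g_{12}=1-a_2a_3$ and $g_{21}=a_1a_2-1$. So $(a_1,a_2,a_3)\mapsto g$ is a diffeomorphism from $\{a_2\ne0\}$ onto $\{g_{11}\ne0\}$. By Lemma \ref{lem:density}, $\Lambda_3$ dominates a multiple of Haar measure on every compact subset of $\{g_{11}\ne0\}$. Next, $(gM_a^{-1})_{11}=ag_{11}-g_{12}$. Uniformly for $g$ in a compact set, this is bounded away from zero for all $a$ in a subset of $[-1,1]$ of measure at least one. The claim follows by integrating over $a$, using Lemma \ref{lem:density} again.
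\end{proof}

\begin{lemma}\label{lem:transparent}
We have $\Lambda_{2n+4}(\|g\|\le10)\to\infty$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Since $\|M_a\|\le1+|a|$, it follows from \eqref{eq:b} that
\[
\int_{\|g\|\le(1+K)^n}\|g\|^{-1}\,\Lambda_n(\dd g)\ge b^n\,.
\]
So there is $R\ge1$, depending on $n$, such that $\mathcal A=\{R\le\|g\|<2R\}$ satisfies $\Lambda_n(\mathcal A)\ge cRb^n/n$.

Let $g,g'\in\mathcal A$. Write $g=k_1\operatorname{diag}(r,1/r)k_2$ and $g'=k_3\operatorname{diag}(1/r',r')k_4$, with rotations $k_i$ and $r,r'\in[R,2R)$. For $h\in\SL$ and $u=k_2hk_3$ we have
\[
ghg'=k_1\begin{pmatrix}u_{11}r/r'&u_{12}rr'\\u_{21}/(rr')&u_{22}r'/r\end{pmatrix}k_4\,.
\]
This has norm at most $10$ if $\|u\|\le2$ and $|u_{12}|\le R^{-2}$. The set of such $h$ has Haar measure at least $cR^{-2}$, and it lies in $\{\|h\|\le2\}$. By Lemma \ref{lem:haar},
\[
\Lambda_{2n+4}(\|g\|\le10)\ge cR^{-2}\Lambda_n(\mathcal A)^2\ge c\,b^{2n}/n^2\,.\qedhere
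\]
\end{proof}

\subsection{Amplification}

\begin{proof}[Proof of Proposition \ref{prop:resonance}]
We first find a closed disc $B\subset\HH$ such that $\nu_j(B)>0$ for all large $j$. Every finite sum of copies of the numbers \eqref{eq:atoms} is an atom of $s(z_j)$. Their real parts are bounded and have opposite signs, and their imaginary parts are positive and small. Add them one at a time, always choosing the one that pushes the real part of the sum towards zero. Stop when the imaginary part first exceeds one. This gives an atom of $s(z_j)$ in a fixed compact subset of $\HH$, and hence the disc $B$. Since the limit point is real, $\nu_j(B)\to0$.

If $\gamma\in B$ and $\|g\|\le10$, then $g\gamma$ lies in a fixed compact subset of $\HH$. So the elements $h$ of a fixed compact subset of $\SL$ that send $g\gamma$ to the interior $B^\circ$ have Haar measure bounded below. By Lemmas \ref{lem:haar} and \ref{lem:transparent}, we may therefore fix $n$ such that $\Lambda_n(g\gamma\in B^\circ)\ge3$ for all $\gamma\in B$. The portmanteau theorem and the compactness of $B$ give, for large $j$,
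\begin{equation}\label{eq:two}
\inf_{\gamma\in B}\Pi_j^{\otimes n}\bigl(g_{a_1}\circ\dots\circ g_{a_n}(\gamma)\in B\bigr)\ge2\,.
\end{equation}

Now work at $z=z_j$. Let $X$ be the number of vertices $x$ in generation $n$ of $T$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item all strict ancestors of $x$ have weight at most $K$;
\item $\Gamma_x\in B$, and the value $\Gamma$ at the root also lies in $B$;
\item no other vertex $y$ of generation $n$ has $\Gamma_y\in B$.
\end{enumerate}
Then $X\le1$, and $X=0$ unless $\Gamma\in B$. Hence $\E X\le\nu_j(B)$.

We compute $\E X$ by applying \eqref{eq:mecke} $n$ times. The value $\Gamma_x$ is integrated against $\nu_j$. Independently, the trees hanging off the path are integrated against a finite measure which does not depend on $j$, and under which the potentials have joint distribution $\Pi_j^{\otimes n}$. Under this measure the number $Y$ of other vertices in generation $n$ is finite. Given the first $n$ generations, their values $\Gamma_y$ are independent with law $\nu_j$. So the event that (c) fails has measure at most $\int\min(1,Y\nu_j(B))$, which tends to zero. Together with \eqref{eq:two}, this gives
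\[
\nu_j(B)\ge\E X\ge(2-o(1))\,\nu_j(B)\,.
\]
This is impossible, since $\nu_j(B)>0$.
\end{proof}

\section{Consequences of the resonance bound}

\subsection{Large weights}

When all weights are large, the resonance bound says that few vertices are resonant. This makes $s$ of order one with positive probability, which in turn contradicts the bound.

\begin{proposition}\label{prop:bulk}
In the setting of Theorem \ref{thm:bulk}, there are $c,d_0>0$ such that for $d\ge d_0$ no limit point at an energy $0<|E|<cd$ is real.
\end{proposition}
\begin{proof}
Choose $K$, independent of $d$, such that $\P(W^*\le Kd)\ge1/2$. Consider a real limit point at $E\ne0$. Since $W^*\ge d$, Proposition \ref{prop:resonance} gives
\[
\E\min(|\Gamma|,1)\le\E\frac2{1+|E+s|}\le\frac2d\,.
\]
So $\E\min(|\Gamma(z_j)|,1)\le3/d$ for large $j$. Condition on $W^*=w\le Kd$. With probability at least $\ee^{-3K}$, no child has $|\Gamma_y(z_j)|>1$. Independently of this event, the sum of the values $|\Gamma_y(z_j)|\le1$ has mean at most $3K$, so it is at most $6K$ with probability at least $1/2$. Passing to the limit, we find $\P(|s|\le6K)\ge\ee^{-3K}/4$. A second use of Proposition \ref{prop:resonance} yields
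\[
1+|E|+6K\ge d\,\ee^{-3K}/4\,.
\]
This fails if $|E|<d\,\ee^{-3K}/8$ and $d$ is large.
\end{proof}

\subsection{The criterion}

For $z\in\HH$ define
\[
F(z)=z+s(z)+\ii\,,\qquad\Phi(z)=\E\frac{W^*}{|F(z)|}\in(0,\infty]\,.
\]
Theorem \ref{thm:criterion} follows from the next two lemmas. The first one transports the resonance bound from the real axis to the upper half-plane.

\begin{lemma}\label{lem:harmonic}
Let $\omega$ be the harmonic measure of $\HH$ seen from $z$. Then $\omega(\R\setminus\Sigma)\le8\sqrt2/\Phi(z)$.
\end{lemma}
\begin{proof}
Set $\sigma=\omega(\R\setminus\Sigma)$, and suppose that $\sigma>0$. For $t>0$ the function $\Re\frac F{F+\ii t}$ is harmonic, with values in $[0,1]$. It is at least $1/2$ where $|F|\ge t$, and it is at most $|F|/t$. This gives Kolmogorov's inequality
\[
\omega\{E:|F(E+\ii0)|\ge t\}\le2|F(z)|/t\,.
\]
Choosing $t=4|F(z)|/\sigma$, we get
\[
\int_{\R\setminus\Sigma}\frac{\omega(\dd E)}{|F(E+\ii0)|}\ge\frac\sigma{2t}=\frac{\sigma^2}{8|F(z)|}\,.
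\]
For almost every $E\notin\Sigma$, the pair $(W^*,s(E+\ii0))$ is a real limit point. Proposition \ref{prop:resonance} then gives $\E[W^*/|F(E+\ii0)|]\le\sqrt2$. Multiplying the last display by $W^*$ and taking the expectation, we find $\sqrt2\,\sigma\ge\sigma^2\Phi(z)/8$.
\end{proof}

\begin{lemma}\label{lem:PhiPsi}
If $\eta=\Im z\ge2$, then $\Phi(z)\ge\min(\eta/4,\Psi(z)/3)$.
\end{lemma}
\begin{proof}
Suppose that $\Phi=\Phi(z)\le\eta/4$, and set $\delta=\E|\Gamma+1/z|<\infty$. We have $\Gamma+1/z=s/(z(z+s))$. Since $|\Gamma'|\le1/2$ and $|F|\ge3$, we also have $|z+s+\Gamma'|\ge|F|/2$. So \eqref{eq:mecke} gives
\[
|z|\,\delta\le\E\sum_y\frac{|\Gamma_y|}{|z+s|}=\E\frac{W^*|\Gamma'|}{|z+s+\Gamma'|}\le2\Phi\Bigl(\frac1{|z|}+\delta\B_{\vphantom{1}}\Bigr)\,.
\]
As $2\Phi\le|z|/2$, we deduce $\delta\le4\Phi/|z|^2\le\eta/|z|^2$. Therefore
\[
\E\bigl[|F|\,\big|\,W^*=w\bigr]\le|z-w/z|+1+\frac{\sqrt w}{|z|}+w\delta\le3|z-w/z|\,,
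\]
where we used $|z-w/z|\ge\Im(z-w/z)=\eta(1+w/|z|^2)$. Jensen's inequality gives $\Phi\ge\Psi(z)/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
The claim is trivial for $\eta<2$. For $\eta\ge2$, let $z=\lambda+\ii\eta$. On $[\lambda-\eta,\lambda+\eta]$ the density of $\omega$ is at least $1/(2\pi\eta)$. By Lemmas \ref{lem:harmonic} and \ref{lem:PhiPsi}, the quantity to be estimated is at most $16\sqrt2\,\pi\max(4,3\eta/\Psi(z))$, and $64\sqrt2\,\pi<300$.
\end{proof}

\section{High energies for power-law weights}\label{sec:high}

In this section Assumption \ref{hyp:power} holds with $\beta=\alpha-1\in(0,1/2)$, so that $W^*$ has density $\asymp d^\beta w^{-1-\beta}$ on $[d,\infty)$. We fix $d_1>0$ and consider
\begin{equation}\label{eq:range}
z=\lambda+\ii\eta\,,\qquad\lambda\ge\lambda_0\,,\qquad0<\eta\le\lambda\,,\qquad d_1\le d\le\lambda^{3/2}\,.
\end{equation}
The large constant $\lambda_0$, and all other constants, depend only on $d_1$ and on the law of $W_0$. We set
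\[
\epsilon=\frac{1-2\beta}4\,,\qquad\kappa=\Bigl(\frac d{\lambda^2}\Bigr)^\beta\,,\qquad\text{so that}\qquad c\lambda^{-1+4\epsilon}\le\kappa\le\lambda^{-\beta/2}\,.
\]
A vertex $x$ is \emph{large} if $|\Gamma_x|>1$. Let $\tilde\Gamma_x=0$ if $x$ is large and $\tilde\Gamma_x=\Gamma_x$ otherwise. Let $\tilde s_x$ be the sum of $\tilde\Gamma_y$ over the children of $x$, and set $m=\E\tilde\Gamma$.

\begin{proposition}\label{prop:high}
In the range \eqref{eq:range} we have
\begin{equation}\label{eq:strong}
\Bigl|m+\frac1z\Bigr|\le\frac1{20\lambda}\,,\qquad\Im m\ge\frac{c\kappa}\lambda\,,\qquad\E|\tilde\Gamma|^2\le\frac C{\lambda^2}\,,\qquad\P\bigl(|\Gamma|>\tfrac12\bigr)\le\ee^{-\lambda^{\epsilon/2}}\,.
\end{equation}
In particular, no limit point at an energy $|E|>\lambda_0\vee d^{2/3}$ is real.
\end{proposition}

The proof is a bootstrap in $\eta$. In Sections \ref{sec:hubs} and \ref{sec:chains} we fix $z$, and we derive \eqref{eq:strong} from the weaker bounds
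\begin{equation}\label{eq:weak}
\Bigl|m+\frac1z\Bigr|\le\frac1{10\lambda}\,,\qquad\Im m\ge\lambda^{-2+3\epsilon}\,,\qquad\E|\tilde\Gamma|^2\le\lambda^{-2+\epsilon}\,,\qquad\P(|\Gamma|>1)\le\ee^{-(\log\lambda)^2}\,.
\end{equation}
Note that these imply $0.6/\lambda\le|m|\le1.1/\lambda$.

\subsection{The hubs}\label{sec:hubs}

A vertex is a \emph{hub} if its weight is at least $\lambda^2/4$. A vertex $x$ of weight $w$ is \emph{regular} if
\[
|\tilde s_x-wm|\le\lambda^\epsilon(1+w/\lambda^2)
\]
and if, in case it is not a hub, it has at most $\lambda^{1/4}$ large children. Given $w$, the variable $\tilde s_x$ is a Poisson sum of terms bounded by one. Its mean is $wm$ and its variance is at most $w\lambda^{-2+\epsilon}$. For a non-hub, the number of large children is Poisson with mean $o(1)$. By Bernstein's inequality, uniformly in $w$,
\begin{equation}\label{eq:irregular}
\P(x\text{ is not regular}\mid w_x=w)\le C\ee^{-c\lambda^\epsilon}\,.
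\end{equation}

For a regular hub, $|\tilde s_x-wm|\le5\lambda^{-2\epsilon}w\Im m$. Hence
\begin{equation}\label{eq:hub}
\Im s_x\ge\Im\tilde s_x\ge\frac w2\Im m\ge\frac{\lambda^{3\epsilon}}8\,,\qquad|\Gamma_x|\le\frac12\,.
\end{equation}
For a regular vertex that is not a hub,
\begin{equation}\label{eq:nonhub}
|z+wm|\ge0.7\lambda\,,\qquad|z+\tilde s_x|\ge\lambda/2\,.
\end{equation}

Let $L=2+10/\beta$. Let $\Omega$ be the event that the root of $T$ has weight at most $\lambda^L$, is regular, has at most $2\lambda^L$ children, and has no large child. We have $\P(W^*>\lambda^L)\le C\lambda^{-10}$. By \eqref{eq:weak} and \eqref{eq:irregular}, we also have $\P(\Omega^c\mid W^*=w)\le\lambda^{-10}$ for $w\le\lambda^L$. On $\Omega$ we have $s=\tilde s$, so that
\begin{equation}\label{eq:meanfield}
\tilde\Gamma=\Gamma=-\frac{1+O(\lambda^{-2\epsilon})}{z+W^*m}\,,\qquad\text{and for a hub}\qquad\Im\Gamma\asymp\Im\frac{-1}{z+W^*m}\,.
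\end{equation}

\begin{lemma}\label{lem:first}
The bounds \eqref{eq:weak} imply the first three bounds of \eqref{eq:strong}.
\end{lemma}
\begin{proof}
Write $z+wm=m(w-\zeta)$ with $\zeta=-z/m$, so that $|\zeta|\asymp\lambda^2$. For $w\ge\lambda^2/4$ we have $|z+wm|\ge w\Im m\ge1$, and hence $|w-\zeta|\ge c\lambda$. Therefore
\[
\E\biggl[\frac1{|z+W^*m|};\,W^*\ge\frac{\lambda^2}4\biggr]\le\frac{C\kappa}\lambda\int_{\lambda^2/4}^\infty\Bigl(\frac{\lambda^2}w\Bigr)^{1+\beta}\frac{\dd w}{|w-\zeta|}\le\frac{C\kappa\log\lambda}\lambda\,.
\]
For $w<\lambda^2/4$ we have $|1/(z+wm)-1/z|\le Cw/\lambda^3$. Moreover $\E\min(W^*,\lambda^2)\le C\kappa\lambda^2$. So \eqref{eq:meanfield} gives
\begin{equation}\label{eq:mclose}
|m+1/z|\le C(\kappa\log\lambda+\lambda^{-2\epsilon})/\lambda=o(1/\lambda)\,,
\end{equation}
which implies the first bound.

If $\eta\ge\lambda/100$, then \eqref{eq:mclose} gives $\Im m\ge c/\lambda$, and the second bound follows. Let $\eta<\lambda/100$. By \eqref{eq:mclose} we have $\Re m<0$ and $\zeta=z^2(1+o(1))$, and
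\[
\Im\zeta=\frac{\eta|\Re m|+\lambda\Im m}{|m|^2}\asymp\lambda(\eta+\lambda^2\Im m)\,.
\]
The interval $|w-\Re\zeta|\le\Im\zeta$ is contained in $[0.8\lambda^2,1.2\lambda^2]$. So $W^*$ falls in it with probability at least $c\kappa\lambda^{-2}\Im\zeta$. On this interval,
\[
\Im\frac{-1}{z+wm}=\frac{\eta+w\Im m}{|m|^2|w-\zeta|^2}\ge\frac{c\lambda}{\Im\zeta}\,.
\]
By \eqref{eq:meanfield} we conclude that $\Im m\ge c\kappa/\lambda$.

For the third bound, a regular hub satisfies $|\Gamma|^2\le8\Im\tilde\Gamma/(\lambda^2\Im m)$, by \eqref{eq:recursion} and \eqref{eq:hub}. A non-hub satisfies $|\Gamma|\le2/\lambda$ on $\Omega$. Hence $\E|\tilde\Gamma|^2\le12\lambda^{-2}+\P(\Omega^c)$.
\end{proof}

\subsection{Chains of large vertices}\label{sec:chains}

By \eqref{eq:hub}, hubs are very rarely large. A vertex of small weight can still become large because of a large child, and we have to show that such chains are short. The reason is that the imaginary part produced by the hubs damps them.

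\begin{lemma}\label{lem:damping}
Assume \eqref{eq:weak}. There is $y_*\ge\ee^{-C(\log\lambda)^2}$ such that $a=\P(\Im\Gamma>y_*)$ satisfies
\[
\E\bigl[W^*\ee^{-aW^*}\bigr]\le1-c\,.
\]
\end{lemma}
\begin{proof}
Let $X=aW^*$ for an arbitrary $a>0$. Since $\beta<1$, we have
\[
\E[1-\ee^{-X}]\le\E\min(X,1)\le C\,\P(X\ge1)\le4C\,\E[1-(1+X)\ee^{-X}]\,,
\]
uniformly in $a$ and $d$. So there is a constant $c_1\in(0,1)$ such that
\begin{equation}\label{eq:concave}
a\,\E\bigl[W^*\ee^{-aW^*}\bigr]\le(1-c_1)\,\E\bigl[1-\ee^{-aW^*}\bigr]\,.
\end{equation}

Set $y_k=\lambda^{-3-2(L+1)k}$ and $a_k=\P(\Im\Gamma>y_k)$. By \eqref{eq:weak}, $a_0\ge\Im m-\lambda^{-3}\ge\lambda^{-3}$. On $\Omega$ we have $|\Gamma|\ge\lambda^{-L-1}$. So by \eqref{eq:recursion}, a child with $\Im\Gamma_y>y_k$ forces $\Im\Gamma>y_{k+1}$ on $\Omega$. Hence
\[
a_{k+1}\ge\E\bigl[1-\ee^{-a_kW^*}\bigr]-C\lambda^{-10}\,.
\]
The sequence $(a_k)$ is nondecreasing in $[\lambda^{-3},1]$, so $a_{k+1}\le(1+c_1/4)a_k$ for some $k\le C\log\lambda$. For this $k$ we get $\E[1-\ee^{-a_kW^*}]\le(1+c_1/2)a_k$. The claim follows from \eqref{eq:concave}, with $y_*=y_k$.
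\end{proof}

\begin{lemma}\label{lem:last}
The bounds \eqref{eq:weak} imply the last bound of \eqref{eq:strong}.
\end{lemma}
\begin{proof}
Let $x$ be regular with $|\Gamma_x|>1/2$. By \eqref{eq:hub}, it is not a hub. By \eqref{eq:nonhub}, $|s_x-\tilde s_x|\ge\lambda/2-2$. Since $x$ has at most $\lambda^{1/4}$ large children, one of them has $|\Gamma_y|\ge\lambda^{1/2}$.

Suppose that $|\Gamma|>1/2$, and iterate this observation. We obtain a descending path $x_0,x_1,\dots$ from the root with $|\Gamma_{x_i}|\ge\lambda^{1/2}$ for $i\ge1$. It is either infinite or ends at a vertex $x_n$ that is not regular, and none of its vertices except possibly the last is a hub. We have $\Im s_{x_0}\le2$, and by \eqref{eq:recursion},
\[
\Im s_{x_{i-1}}\ge\Im\Gamma_{x_i}\ge\lambda\Im s_{x_i}\,.
\]
Hence $\Im s_{x_i}\le2\lambda^{-i}$. Choose $i_0=O(\log\lambda)$ with $2\lambda^{-i_0}\le y_*$. For $i\ge i_0$, all children of $x_i$ then have $\Im\Gamma_y\le y_*$.

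Consider the descending paths $x_0,\dots,x_n$ such that $x_i$ is not a hub for $i<n$, and such that for $i_0\le i<n$ all children of $x_i$ other than $x_{i+1}$ have $\Im\Gamma_y\le y_*$. By \eqref{eq:mecke} and Lemma \ref{lem:damping}, their expected number is at most $\lambda^{2i_0}(1-c)^{(n-i_0)_+}$. So the infinite case has probability zero. The conditions on the path do not involve $T_{x_n}$, whereas the regularity of $x_n$ depends only on $T_{x_n}$. Summing over $n$ and using \eqref{eq:irregular}, we get
\[
\P\bigl(|\Gamma|>\tfrac12\bigr)\le Ci_0\,\lambda^{2i_0}\,\ee^{-c\lambda^\epsilon}\le\ee^{-\lambda^{\epsilon/2}}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
At $\eta=\lambda$ we have $|\Gamma|\le1/\lambda$ and $|s|\le\xi/\lambda$. Hence $|\Gamma+1/z|\le C\min(\xi,\lambda^2)/\lambda^3$, which has expectation $O(\kappa/\lambda)$. So \eqref{eq:weak} holds at $\eta=\lambda$.

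Suppose that \eqref{eq:weak} holds at some $\eta$. By Lemmas \ref{lem:first} and \ref{lem:last}, so does \eqref{eq:strong}. If $\eta-\lambda^{-11}\eta^2\le\eta'\le\eta$, then $|\Gamma(\lambda+\ii\eta')-\Gamma(\lambda+\ii\eta)|\le4\lambda^{-11}$ deterministically. The truncation plays no role on the event $|\Gamma(\lambda+\ii\eta)|\le1/2$. So \eqref{eq:strong} at $\eta$ implies \eqref{eq:weak} at $\eta'$. The iterates of $\eta\mapsto\eta-\lambda^{-11}\eta^2$ tend to zero, which proves \eqref{eq:strong} in the whole range.

The second bound of \eqref{eq:strong} shows that every limit point at $E>\lambda_0\vee d^{2/3}$ has $\E[\Im\Gamma;|\Gamma|\le1]>0$. Negative energies follow from $\Gamma(-\bar z)=-\overline{\Gamma(z)}$.
\end{proof}

\section{The singular spectrum}

In this section the weight distribution is again arbitrary. We prove the following.

\begin{proposition}\label{prop:pure}
Let $U$ be a nonempty open set such that no limit point at any $E\in U$ is real. Then $U$ is extended.
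\end{proposition}

Let $I\subset U$ be a compact interval. By compactness, there are a compact set $\mathcal K\subset\HH$ and $p>0$ such that $\nu_z(\mathcal K)\ge p$ whenever $\Re z\in I$ and $\Im z$ is small enough. Consequently,
\begin{equation}\label{eq:open}
\P\bigl(\Gamma(E+\ii0)\in\mathcal K\bigr)\ge p\qquad\text{for almost every }E\in I\,.
\end{equation}
In particular $\Tree$ is infinite with positive probability, and Definition \ref{def:extended}(i) follows from Lemma \ref{lem:dichotomy}. The rest of the section is devoted to (ii). We shall use the following elementary fact twice.
\begin{enumerate}[label=(R)]
\item If a closed subspace $V$ reduces a self-adjoint operator $H$, and a bounded symmetric operator $P$ vanishes on $V$, then $V$ reduces $H+P$, and the two operators agree on $V$.
\end{enumerate}

\subsection{The support of a singular state}

Label the vertices in the Ulam--Harris way, and let $\mu=\sum_x\theta_x\mu_{xx}$ with fixed positive summable coefficients $\theta_x$. The matrix $Q_{xy}(E)=\dd\mu_{xy}/\dd\mu$ is real and nonnegative definite. It satisfies
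\begin{equation}\label{eq:eigen}
\sum_{y\sim u}Q_{xy}=E\,Q_{xu}
\end{equation}
for $\mu$-almost every $E$. Let $G_\mu$ be the Stieltjes transform of $\mu$. By Poltoratski's theorem (see \cite{JL04}), for $\mu^{\rm sing}$-almost every $E$,
\begin{equation}\label{eq:poltoratski}
|G_\mu(E+\ii\eta)|\to\infty\qquad\text{and}\qquad\frac{G_{xy}(E+\ii\eta)}{G_\mu(E+\ii\eta)}\to Q_{xy}(E)\qquad\text{as }\eta\downarrow0\,.
\end{equation}
For such $E$, define the nonempty set $S(E)=\{x:Q_{xx}(E)>0\}$.

If $\{x,y\}$ is an edge of a tree, Schur's formula gives $G_{xx}G_{yy}-G_{xy}^2=-G_{xy}$. By \eqref{eq:poltoratski} it follows that $Q_{xx}Q_{yy}=Q_{xy}^2$. So $Q$ has rank one on each connected component $S'$ of $S(E)$. For $x\in S'$, the function $\psi=Q_{x\,\cdot}$ therefore vanishes nowhere on $S'$, and it vanishes outside $S(E)$.

If some component $S'$ is finite, then by \eqref{eq:eigen} the restriction of $\psi$ to $S'$ is an eigenvector of the finite tree $S'$, so that $E\in\Exc$. Otherwise $\Tree$ is infinite and $E$ belongs to one of the sets
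\begin{align*}
Z_1&=\{E\in U:S(E)=\Tree\}\,,\\
Z_2&=\{E\in U:S(E)\ne\Tree\text{, and }S(E)\text{ has an infinite component}\}\,.
\end{align*}
We take $Z_1$ and $Z_2$ inside a Lebesgue null set that carries $\mu^{\rm sing}$. Proposition \ref{prop:pure} then follows from the two lemmas below.

\subsection{States of full support}

\begin{lemma}
Almost surely on the event that $\Tree$ is infinite, $\mu(Z_1)=0$.
\end{lemma}
\begin{proof}
When generation $n$ is nonempty, let $v$ be its first vertex and let $u$ be the parent of $v$. Let $\mathcal G_n$ be the $\sigma$-algebra generated by the unweighted tree with the strict descendants of $v$ deleted. Given $\mathcal G_n$, the tree $T_v$ is a copy of $T$. Let $A_n$ be the adjacency operator of $\Tree\setminus T_v$, and set
\[
h_z(\gamma)=\bigl\langle\one_o,(A_n-\gamma\one_u\one_u^*-z)^{-1}\one_o\bigr\rangle\,,\qquad\Im\gamma\ge0\,.
\]
Then $G_{oo}(z)=h_z(\Gamma_v(z))$, and $h_z$ is a bounded holomorphic map from $\HH$ to $\HH$. By Poisson's formula, $z\mapsto h_z(\ii)$ is the Stieltjes transform of
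\[
\hat\mu_n=\int\mu^{(t)}\,\frac{\dd t}{\pi(1+t^2)}\,,
\]
where $\mu^{(t)}$ is the spectral measure of $A_n-t\one_u\one_u^*$ at $\one_o$. This measure is $\mathcal G_n$-measurable.

Let $\chi\ge0$ be continuous and supported in $I$. By Harnack's inequality, $\Im h_z(\gamma)\ge c\Im h_z(\ii)$ for $\gamma$ in a neighbourhood of $\mathcal K$. Taking boundary values and using \eqref{eq:open}, we get
\begin{equation}\label{eq:dominate}
\E\bigl[\mu^{\rm ac}_{oo}(\chi)\,\big|\,\mathcal G_n\bigr]\ge cp\,\hat\mu_n^{\rm ac}(\chi)\,.
\end{equation}

Next we bound the singular part of $\hat\mu_n$. Let $V\subset\ell^2(\Tree\setminus T_v)$ be the orthogonal complement of the cyclic subspace of $\one_u$ for $A_n$. Let $\phi$ be the projection of $\one_o$ onto $V$. Then $\mu^{(t)}$ is the sum of the spectral measure $\mu_\phi$ of $\phi$, which does not depend on $t$, and of a measure that is absolutely continuous with respect to the spectral measure at $\one_u$. By spectral averaging \cite{SW86}, the average over $t$ of the second term is absolutely continuous. Hence $\hat\mu_n^{\rm sing}\le\mu_\phi$.

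By (R), the space $V$ also reduces $A_\Tree$. So $\mu_\phi\le\mu_{oo}$, and $V$ is orthogonal to the cyclic subspace of $\one_u$ for $A_\Tree$. On $Z_1$ the matrix $Q$ has rank one and $Q_{uu}>0$, so this cyclic subspace contains the spectral projection of $\one_o$ onto $Z_1$. Therefore $\mu_\phi(Z_1)=0$. Altogether,
\[
\hat\mu_n^{\rm ac}(\chi)\ge\hat\mu_n(\chi)-\int_{Z_1^c}\chi\,\dd\mu_{oo}\,.
\]

Now let $n\to\infty$ on the event that $\Tree$ is infinite. The finitely supported vectors form a core, so for each $t$ we have strong resolvent convergence. Hence $\hat\mu_n\to\mu_{oo}$ weakly. Since $\mathcal G_n$ determines the first $n$ generations, the left-hand side of \eqref{eq:dominate} converges to $\mu_{oo}^{\rm ac}(\chi)$ in $L^2$. We conclude that almost surely
\[
\mu^{\rm ac}_{oo}(\chi)\ge cp\int_{Z_1}\chi\,\dd\mu_{oo}
\]
for a countable dense family of functions $\chi$. As $|Z_1|=0$, the measure $\mu_{oo}$ does not charge the part of $Z_1$ in the interior of $I$. Finally, $I$ was arbitrary, and $\mu$ is equivalent to $\mu_{oo}$ on $Z_1$.
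\end{proof}

\subsection{States with a zero}

Say that a vertex $y$ is \emph{closed at $E$} if $\Gamma_y(E+\ii\eta)$ has a finite real limit as $\eta\downarrow0$. A descending ray $x_0,x_1,\dots$ is \emph{closed at $E$} if, for every $i$, all children of $x_i$ other than $x_{i+1}$ are closed at $E$.

\begin{lemma}
Almost surely, $\mu(Z_2)=0$.
\end{lemma}
\begin{proof}
We first show that for each fixed $E\in U$, almost surely no ray from the root of $T$ is closed at $E$. Take a limit point along a sequence $E+\ii\eta_j$. Set $r=\nu(\R)$ and $a=\nu(\HH)$, so that $a>0$ by assumption. If all children have finite values and at least one of these lies in $\HH$, then so does the value at the root. Hence, by the strict convexity of $f$,
\[
a\ge f(r+a)-f(r)>af'(r)\,.
\]
So $f'(r)<1$. The probability that a vertex is closed at $E$ is at most $r$. The expected number of paths of length $n$ that can begin a closed ray is therefore at most $f'(r)^n$, which tends to zero.

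Now let $E\in Z_2$, and let $S'$ be an infinite component of $S(E)$. It has a neighbour $u\notin S(E)$. Equation \eqref{eq:eigen} at $u$, for the function $\psi$ of the component $S'$, shows that $u$ has another neighbour $y\in S(E)\setminus S'$. Since $S'$ is infinite, it contains a descending ray, and we may start this ray at a vertex $x$ in a later generation than $u$. Then $T_x$ is disjoint from $u$ and from the component $\Tree^{y,u}$ of $\Tree\setminus\{u\}$ that contains $y$. The ray is closed at $E$. Indeed, for every child $y'$ of a vertex $x'\in S'$, \eqref{eq:poltoratski} gives
\[
\Gamma_{y'}=-\frac{G_{x'y'}}{G_{x'x'}}\longrightarrow-\frac{Q_{x'y'}}{Q_{x'x'}}\in\R\,.
\]

There are countably many triples $(u,y,x)$, so we may fix one. Let $\mu^{y,u}$ be the spectral measure of $\Tree^{y,u}$ at $\one_y$. The spectral subspace of $A_\Tree$ for the set $\{Q_{uu}=0\}$ is orthogonal to $\one_u$ and to $A_\Tree\one_u$. Apply (R) to the perturbation that deletes the edges at $u$. It shows that $\mu_{yy}\le\mu^{y,u}$ on $\{Q_{uu}=0\}$. Hence $\mu$ is absolutely continuous with respect to $\mu^{y,u}$ on $\{Q_{uu}=0,\,Q_{yy}>0\}$. But $\mu^{y,u}$ is determined by the tree outside $T_x$, and given that part of the tree, $T_x$ is a copy of $T$. By the first paragraph and Fubini's theorem, almost surely $\mu^{y,u}$ does not charge the set of $E\in U$ at which some ray from $x$ is closed.
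\end{proof}

\section{Proofs of the remaining results}

Since $0\in\Exc$, adding the point $0$ to an extended set gives an extended set, provided the result is open.

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
Apply Propositions \ref{prop:bulk} and \ref{prop:pure} to $U=(-cd,cd)\setminus\{0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scalefree}]
Part (ii) follows from Proposition \ref{prop:high} with $d_1=d$, together with Proposition \ref{prop:pure}. For part (i), take $d_1=1$. For large $d$ we have $cd>\lambda_0\vee d^{2/3}$, where $c$ is the constant of Proposition \ref{prop:bulk}. The ranges of Propositions \ref{prop:bulk} and \ref{prop:high} then cover $\R\setminus\{0\}$, and Proposition \ref{prop:pure} applies to this set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
We have $\bar\mu(J\setminus\Exc)>0$ by Definition \ref{def:extended}(i). Under local convergence, the empirical distribution function of the eigenvalues of $A$ converges uniformly, in probability, to that of $\bar\mu$ \cite[Theorem 2.5]{Bor17}. This gives the first bound, for any finite $\Exc_\epsilon\subset\Exc$.

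Choose $\Exc_\epsilon$ such that $\bar\mu(\Exc\setminus\Exc_\epsilon)\le\epsilon^6$. By the uniform convergence, there is $\delta>0$ such that, with probability tending to one, at most $\epsilon N/2$ eigenvalues satisfy $0<\operatorname{dist}(\lambda_i,\Exc_\epsilon)<\delta$. Let $J'=\{E\in J:\operatorname{dist}(E,\Exc_\epsilon)\ge\delta\}$. Let $\mathcal A$ be the set of probability measures that have an atom of mass at least $\epsilon^2$ in $J'$. It is weakly closed. Almost surely all atoms of $\mu_{oo}$ in $J$ lie in $\Exc$, and so
\[
\P(\mu_{oo}\in\mathcal A)\le\epsilon^{-2}\bar\mu(J'\cap\Exc)\le\epsilon^4\,.
\]

By local convergence and essential self-adjointness, the empirical law of the spectral measures of $A$ at the $N$ vertices converges in probability to the law of $\mu_{oo}$. Hence, with probability tending to one, at most $2\epsilon^4N$ vertices have a spectral measure in $\mathcal A$. If $\lambda_i\in J'$ and $|\mathbf q_i(x)|\ge\epsilon$, then $x$ is such a vertex. Each vertex arises in this way for at most $\epsilon^{-2}$ indices $i$. This leaves at most $2\epsilon^2N\le\epsilon N/2$ indices, which proves the second bound.
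\end{proof}

\end{document}
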